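\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hx}{\hat{x}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
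\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Stationary measures on homogeneous bundles]{Stationary measures on homogeneous bundles without expansion and a conjecture of Gorodnik, Li and Sert}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the stationary measures of Zariski dense random walks of $\SL_2(\R)$ on homogeneous bundles over the projective line, assuming a finite first moment and no expansion along the fibres. This settles the case left open by Gorodnik, Li and Sert. Their conjecture that the fibre measures are homogeneous turns out to hold only modulo a diagonalizable flow, and for lattices of rank three we determine exactly when it fails.
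\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper describes all stationary measures for Zariski dense random walks of $\SL_2(\R)$ on a class of bundles over the circle with homogeneous fibres. The class contains every bundle over a circle considered by Gorodnik, Li and Sert \cite{GLS}, including their open Case 2.3.b. We then apply the description to spaces of lattices. There it disproves the conjecture made in \cite{GLS} for the open case, and shows what is true instead.\\

The classification theorems of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, Benoist and Quint \cite{BQ1,BQ2}, Eskin and Lindenstrauss \cite{EL}, Simmons and Weiss \cite{SW} and Prohaska, Sert and Shi \cite{PSS} rest on some form of expansion of tangent vectors. On our bundles the walk may contract a fixed subspace of the tangent space to the fibre. Two nearby points of one fibre then need not separate.

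Our starting point is an idea of Aggarwal and Ghosh \cite{AG}, who met this difficulty on the torus bundle of affine lattices. They run the exponential drift with two points that differ \emph{in the base} of the bundle, where the measure is known. The bundle converts this difference into a drift along the fibre, in a direction which need not be expanded. We do the same over the circle. In \cite{AG} the base carries Haar measure, and the Lebesgue density theorem supplies the two points. Our base carries the Furstenberg measure, which may be singular, and we obtain them from an information estimate instead.\\

The precise statements follow.

\subsection*{Random walks}
Let $H=\SL_2(\R)$, $K=\mathrm{SO}(2)$,
$$
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix},
$$
and $P=\{a_tu_s\}$. Throughout, $\mu$ is a probability measure on $H$ with $\int\log\|w\|\,d\mu(w)<\infty$ whose support generates a Zariski dense subgroup $\Gamma_\mu$. Its stationary measure on $\mathbb{P}^1(\R)$ is denoted by $\nu_F$.

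Let $S$ be a second countable real Lie group with Lie algebra $\fs$, let $\Lambda<S$ be discrete, and put $Y=S/\Lambda$. Let $\varphi:P\to S$ be a continuous homomorphism. We assume:
\begin{itemize}
\item[(A1)] the group $\{\Ad\varphi(a_t)\}$ is diagonalizable over $\R$;
\item[(A2)] every homomorphism $\mathfrak{sl}_2(\R)\to\fs$ integrates to $H$.
\end{itemize}
Condition (A2) holds for linear groups. It passes to closed subgroups and, by Levi's theorem, to quotients.

The group $H$ acts on the left on
$$
X=H\times_PY,\qquad [hp,y]=[h,\varphi(p)y].
$$
We identify $X$ with $K\times Y$ and write $\nu_k$, $k\in K$, for the fibre measures of a measure $\nu$ on $X$. A probability measure on $Y$ is \emph{homogeneous} if it is carried by one closed orbit of its stabilizer.

\begin{defn}
A \emph{reduction} is a pair $(L,m_0)$, where $L<S$ is a closed connected subgroup normalized by $\varphi(P)$ and $m_0$ is an $L$-invariant probability measure on a single $L$-orbit in $Y$. We then put $S'=N_S(L)/L$, let $\varphi':P\to S'$ be the induced map, and let $Y'=N_S(L)m_0$ be the set of translates of $m_0$.
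\end{defn}
The orbit carrying $m_0$ is closed \cite[Thm.~1.13]{Rag}. Hence $L$ is the identity component of the stabilizer of $m_0$, and $Y'$ is the quotient of $S'$ by a discrete subgroup.

\begin{defn}
A \emph{splitting} of $\varphi$ consists of a homomorphism $\rho:H\to S$ and a one-parameter subgroup $(c_t)$ commuting with $\rho(H)$, such that $\varphi(a_tu_s)=c_t\,\rho(a_tu_s)$. Either of them may be trivial.
\end{defn}
By (A1), the flow $(c_t)$ is $\Ad$-diagonalizable. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $\nu$ be an ergodic $\mu$-stationary probability measure on $X$. There are a reduction $(L,m_0)$, a splitting $(\rho,c)$ of $\varphi'$, an ergodic $\mu$-stationary probability measure $\nu'$ on $H\times_PY'$ and a probability measure $\lambda$ on $Y'$ with the following properties.
\begin{enumerate}
\item The measures $\nu$ and $\nu'$ have the same projection to $K$, and $\nu_k=\int_{Y'}m\,d\nu'_k(m)$ for almost every $k$.
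\item Almost every $\nu'_k$ is $(c_t)$-invariant, and the two-to-one map
$$
H\times_PY'\to\mathbb{P}^1(\R)\times Y',\qquad [k,y]\mapsto(\R ke_1,\rho(k)y)\quad(k\in K),
$$
sends $\nu'$ to $\nu_F\otimes\lambda$.
\item The measure $\lambda$ is invariant under $(c_t)$ and $\rho(\Gamma_\mu)$. Almost all of its $\rho(\Gamma_\mu)$-ergodic components are homogeneous, with compact support contained in finitely many orbits of the centralizer of $\rho(H)$ in $S'$.
\end{enumerate}
\end{thm}

\begin{rem}
There is a converse. Let $\lambda$ be invariant under $(c_t)$ and $\rho(\Gamma_\mu)$, and let $\nu_K$ be the symmetric lift of $\nu_F$ to $K$. Then $\int\delta_k\otimes\rho(k)^{-1}\lambda\,d\nu_K(k)$ is stationary, and (1) turns it into a stationary measure on $X$. In the theorem, this lift has at most two ergodic components and $\nu'$ is one of them.
\end{rem}

\begin{rem}
If $\rho$ is trivial, the theorem says that the fibre measures of $\nu$ are $\varphi(P)$-invariant. In general, the one ingredient which is not algebraic is the $(c_t)$-invariant law of the homogeneous components of $\lambda$. Theorem \ref{thm:three} shows that it cannot be removed.
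\end{rem}

\subsection*{Spaces of lattices}
We recall the setting of \cite{GLS}. Let $G=\PGL_n(\R)$, let $Q<G$ be parabolic, let $S$ be a semisimple algebraic quotient of $Q$, and let $R<Q$ be the preimage of a discrete subgroup $\Lambda<S$. Let $H_0<G$ be a copy of $\SL_2(\R)$ or $\PGL_2(\R)$ such that $H_0\cap Q$ is a proper parabolic subgroup of $H_0$. Denote by $X_{\mathcal C}$ the part of $G/R$ lying over the circle $\mathcal C=H_0Q/Q$.

\begin{conj}[Homogeneous fibres, \cite{GLS}]\label{conj}
Suppose that $H_0\cap Q\to S$ has finite kernel. For a Zariski dense probability measure on $H_0$ with finite first moment, every ergodic stationary measure on $X_{\mathcal C}$ is, in a suitable trivialization, the product of the Furstenberg measure and a homogeneous measure on $S/\Lambda$. In particular its fibre measures are homogeneous.
\end{conj}

The space $X$ is an $H$-equivariant double cover of $X_{\mathcal C}$, and ergodic stationary measures lift to ergodic stationary measures. So Theorem \ref{thm:main} applies. If the walk visits both components of $\PGL_2(\R)$, one applies it to the law of the first return to $\mathrm{PSL}_2(\R)$. This law is Zariski dense, has a finite first moment, and keeps every stationary measure stationary.

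For spaces of lattices, a nontrivial $\rho$ requires $\Gamma_\mu$ to have integral traces.

\begin{cor}\label{cor:trace}
Let $Y=\PGL_d(\R)/\PGL_d(\Z)$. If the trace of some element of $\Gamma_\mu$ is not an algebraic integer, then the fibre measures of every $\mu$-stationary probability measure on $X$ are $\varphi(P)$-invariant.
\end{cor}

Now let $H$ act linearly on $\R^n$, and let $E$ be a three-dimensional subspace which is $P$-invariant but not $H$-invariant. Assume that $(u_s)$ acts nontrivially on $E$. Let $X(E)$ be the space of homothety classes of lattices in the subspaces $hE$, $h\in H$. This is a space $X_{\mathcal C}$ as in the conjecture.

If $u_1$ has a single Jordan block on $E$, then $\varphi$ extends to $H$. The bundle is then a product, and homogeneity is known \cite{BQ2,EL,GLS}. Otherwise $E$ has a basis in which
\begin{equation}\label{eq:kappa}
a_t=e^{pt}\operatorname{diag}(e^t,e^{-t},e^{\kappa t}),\qquad u_s=I+sE_{12},
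\end{equation}
with integers $p$ and $\kappa=\kappa(E)$. For $\kappa=0$ the bundle is again a product. The other values are the open ones.

\begin{thm}\label{thm:three}
Let $E$ be as in \eqref{eq:kappa}.
\begin{enumerate}
\item If $\kappa\notin\{0,3,-3\}$, then $X(E)$ carries exactly one $\mu$-stationary probability measure. Its fibre measures are the Haar measures.
\item If $\kappa=\pm3$, then $X(E)$ carries an ergodic $\mu$-stationary probability measure almost none of whose fibre measures is homogeneous.
\end{enumerate}
\end{thm}

\begin{rem}
For $\R^4=\R^2\oplus\R^2$ and $E=\R^2\oplus\R e_1$ we have $\kappa=1$, and (1) applies. For $\R^6=\R^2\oplus\mathrm{Sym}^3\R^2$ and $E=\R^2\oplus\R e_1^3$ we have $\kappa=3$. So Conjecture \ref{conj} fails for lattices of rank three in $\R^6$, whatever $\mu$ is. The counterexample is short, and the main work lies in the classification.
\end{rem}

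\subsection*{Previous work}
Random walks on such bundles were first studied by Sargent and Shapira \cite{SS}, for lattices of rank two in $\R^3$. Gorodnik, Li and Sert \cite{GLS} treated the case where $\varphi(u_s)$ is trivial. They also showed that $\varphi$ extends to $H_0$ when $H_0$ is irreducible, which reduces that case to \cite{BQ2,EL}. As far as we know, no classification was available when $\varphi(u_s)$ is nontrivial and $\varphi$ does not extend. Our proof does not use these results. Its only deep input is Ratner's theorem \cite{Ratner}.

Besides \cite{AG}, we borrow several devices. The reparametrized shearing of Section \ref{sec:drift} goes back to Ratner and to Margulis and Tomanov \cite{MT}. It was used for fractal measures on horocycles in \cite{FS,MO}. Choosing two good times at once by a density argument follows \cite{EM,EL}. Section \ref{sec:limit} uses Hunt's construction \cite{Hunt} of chains started in the infinite past. Section \ref{sec:pairs} adapts the asymptotic pairs of Blanchard, Host and Ruette \cite{BHR}, with partitions in the style of Ma\~n\'e \cite{Mane}. The induction through Ratner's theorem follows \cite{BQ1,BQ2}.

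\subsection{Structure of the paper}
There are two parts. The first, Sections \ref{sec:walks}--\ref{sec:proof}, proves Theorem \ref{thm:main}. Sections \ref{sec:walks} and \ref{sec:facts} fix notation. Section \ref{sec:limit} decomposes a lift of $\nu$ into limit measures, and Section \ref{sec:pairs} constructs pairs of points which differ in the base. Section \ref{sec:drift} uses them to produce a symmetry of the limit measures. A unipotent symmetry lowers the dimension of $S$ (Section \ref{sec:ratner}). Any other symmetry untwists the bundle (Section \ref{sec:untwisted}).\\

The second part is Section \ref{sec:lattices}, which proves Corollary \ref{cor:trace} and Theorem \ref{thm:three}.

\section{Random Walks}\label{sec:walks}

\subsection{Notation}
Write $\varphi(a_t)=\exp(t\sa)$ and $\varphi(u_s)=\exp(s\se)$, so that $[\sa,\se]=2\se$. The eigenvalues of $\ad\sa$ are called \emph{weights}, and $\fs^-$ is the sum of the negative weight spaces. Put
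$$
D=\ad\se,\qquad \fv=\ker D\cap\im D.
$$
The operator $D$ raises weights by $2$, so it is nilpotent, and $\se=-\frac12D\sa$ lies in $\im D$. The space $\fv$ is a subalgebra, since $[V,DV']=D[V,V']$ when $DV=0$. Its elements are $\ad$-nilpotent, by Jacobson's lemma that a matrix $[A,B]$ commuting with $A$ is nilpotent \cite[Ch.~II]{Jac}.

Fix a $\mu$-stationary probability measure $\nu$ on $X$. We use four systems.\\

{\bf The system $(B,\beta)$.} This is $B=H^{\N}$ with $\beta=\mu^{\otimes\N}$. We call the coordinates $w_1,w_2,\dots$ \emph{letters} and write $W_n=w_n\cdots w_1$.\\

{\bf The system $(\Omega,\bP)$.} A point of $\Omega$ is a \emph{trajectory} $(w_n,x_n)_{n\in\Z}$ with $x_n=w_nx_{n-1}\in X$. Under $\bP$, each $x_n$ has law $\nu$, and $(w_i)_{i>n}$ has law $\beta$ and is independent of $(w_i,x_i)_{i\le n}$. The shift preserves $\bP$, and it is ergodic if $\nu$ is. We write $x_n=[k_n,y_n]$ with $k_n\in K$.\\

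{\bf The system $(\hX,\hat\nu)$.} Let $\hX$ be the quotient of $H\times Y$ by the relation $[hu_s,y]=[h,\varphi(u_s)y]$. The \emph{height} of a point is $\hgt[h,y]=\log\|he_1\|$. The Lie group
$$
\cN=\{(t,g)\in\R\times S:\ \Ad(g)\se=e^{2t}\se\}
$$
acts on $\hX$ by $(t,g)[h,y]=[ha_{-t},gy]$. This action commutes with that of $H$. The flow $\alpha_t=(t,\varphi(a_t))$ lowers heights by $t$, and $\hX/\alpha=X$. The lift
\begin{equation}\label{eq:lift}
\hat\nu=\int_\R\int_X\delta_{[ka_{-t},\varphi(a_t)y]}\,d\nu(k,y)\,dt
\end{equation}
is an $\alpha$-invariant, $\mu$-stationary Radon measure.\\

{\bf The system $(\widehat\Omega,\bQ,\alpha_t)$.} A trajectory lifts to a trajectory $(\hx_n)$ in $\hX$ once $t_0=\hgt\hx_0$ is chosen. Put $t_n=\hgt\hx_n$. The measure $\bP\otimes dt_0$ on lifted trajectories is shift-invariant. The stationary increments $t_n-t_{n-1}$ are integrable. By Furstenberg's theorem \cite[Ch.~II]{BL} and the ergodic theorem, $t_n\to\pm\infty$ as $n\to\pm\infty$. Hence, for every $l\in\R$, the set
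$$
\mathcal D_l=\{t_0>l,\ \ t_n\le l\text{ for all }n<0\}
$$
is a fundamental domain for the shift. Its measure is at most $\int\log\|w\|\,d\mu$.

Let $\widehat\Omega$ be the space of lifted trajectories modulo the shift, and let $\bQ$ be the normalized quotient measure. The flow $\alpha_t$ preserves $\bQ$, and it is ergodic if $\nu$ is. Since $\mathcal D_l$ depends only on the past, we have:
\begin{equation}\label{eq:markov}
\parbox{0.8\textwidth}{under $\bQ$, the letters after the first passage above height $l$ have law $\beta$ and are independent of the trajectory up to that time.}
\end{equation}

\section{Basic Facts and Observations}\label{sec:facts}

We use two more classical facts \cite[Ch.~II]{BL}. First, $\nu_F$ has no atoms, and the line $\R k_0e_1$ is almost surely a function of $(w_n)_{n\le0}$. Second, $\beta$-almost surely $\|W_n\|\to\infty$ and $W_n^{\mathsf T}W_n/\|W_n\|^2$ converges to an orthogonal projection of rank one, whose kernel $\ell$ has a law without atoms.

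For $h\in H$ with $he_1\notin\ell$, define $s(h)\in\R$ by $hu_{-s(h)}e_2\in\ell$. For fixed $h$ this is a random variable on $B$ without atoms. Write $W_nh\in K\{a_t\}u_{s_n(h)}$. Then $s_n(h)=\langle W_nhe_1,W_nhe_2\rangle/\|W_nhe_1\|^2$, so almost surely
\begin{equation}\label{eq:sn}
s_n(h')\to s(h)\qquad\text{as }n\to\infty\text{ and }h'\to h.
\end{equation}

Along a trajectory, let $\ell_n$ be the line $\ell$ defined by $(w_i)_{i>n}$, so that $\ell_n=w_n\ell_{n-1}$. Let $h_n$ be the element of $k_n\{u_s\}$ with $h_ne_2\in\ell_n$. The sequence $(h_n)$ is stationary, and $w_nh_{n-1}\in h_n\{a_t\}$. Hence every lifted trajectory has the form
\begin{equation}\label{eq:frame}
\hx_n=[h_na_{t_n},y]\qquad(n\in\Z),
\end{equation}
with $y\in Y$ independent of $n$.

\begin{lem}\label{lem:visits}
Let $I$ be a bounded interval. The number of $n\ge0$ with $\hgt(W_nx)\in I$ is bounded in $L^2(\beta)$, uniformly in $x\in\hX$.
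\end{lem}
\begin{proof}
Since $\ell$ has no atoms, there is $\delta>0$ such that each unit vector $v$ is at distance at least $\delta$ from $\ell$ with probability at least $3/4$. So there is $n_0$, independent of $v$, such that with probability at least $1/2$ we have $\log\|W_nv\|>|I|$ for all $n\ge n_0$. By the Markov property, more than $jn_0$ visits occur with probability at most $2^{-j}$.
\end{proof}

\begin{lem}\label{lem:vector}
Let $\nu$ be ergodic. Let $Y_0\subset Y$ be a $\varphi(P)$-invariant Borel set with $\nu(K\times Y_0)=1$, and let $\mathbf v:Y_0\to(\bigwedge^d\fs)/\{\pm1\}$ be Borel and $\varphi(P)$-equivariant. Then $\mathbf v(y_0)$ is almost surely equal to one vector, and $\varphi(P)$ fixes this vector.
\end{lem}
\begin{proof}
Use \eqref{eq:frame} with $t_0=0$. The sequence
$$
\varphi(h_n^{-1}k_n)\mathbf v(y_n)=\varphi(a_{t_n})\mathbf v(y)
$$
is stationary, hence recurrent. By (A1), $\mathbf v(y)$ is fixed by $\varphi(a_t)$. So $\mathbf v(y_0)$ is fixed by $\{\varphi(u_{-s}a_tu_s):t\in\R\}$ for $s=s(k_0)$. Given $x_0$, the law of $s$ has no atoms, and two such conjugates generate $P$. Thus $\mathbf v(y_0)$ is fixed by $\varphi(P)$. It is then shift-invariant, hence constant.
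\end{proof}

\section{Limit Measures}\label{sec:limit}

For $f\in C_c(\hX)$ and $x\in\hX$, put $O_f(x)=\sum_{n\ge0}f(W_nx)$. By Lemma \ref{lem:visits},
\begin{equation}\label{eq:L2}
\|O_f(x)\|_{L^2(\beta)}\le C\|f\|_\infty,
\end{equation}
where $C$ depends only on the range of heights in the support of $f$.

\begin{defn}
A sequence $(x_j)$ in $\hX$ is \emph{generic} for a Radon measure $\zeta$ if $\hgt x_j\to-\infty$ and, for every $f\in C_c(\hX)$, the functions $O_f(x_j)$ converge weakly in $L^2(\beta)$ to the constant $\zeta(f)$.
\end{defn}

\begin{prop}\label{prop:zeta}
For $\bQ$-almost every trajectory, $(\hx_{-n})_{n\ge0}$ is generic for a Radon measure $\zeta$. The map from trajectories to $\zeta$ commutes with $\alpha_t$, and $\int\zeta\,d\bQ$ is a positive multiple of $\hat\nu$.
\end{prop}
\begin{proof}
Let $f\ge0$ and $F(x)=\int O_f(x)\,d\beta$. Then $F$ is bounded and $\int F(wx)\,d\mu(w)=F(x)-f(x)$. So $F(W_nx)$ is a bounded supermartingale. Its expected number of upcrossings of a given interval is bounded independently of $x$, and so is the expected sum of its squared increments. By Cauchy--Schwarz, the same holds for each $m$ for the expectation of $\sum_n\Delta_m(W_nx)$, where
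$$
\Delta_m(x)=\int\big(F(W_mx)-F(x)\big)^2\,d\beta.
$$

Apply these bounds at the first passage above height $-l$, using \eqref{eq:markov}, and let $l\to\infty$. By monotone convergence, the two-sided sequence $F(\hx_n)$ almost surely has finitely many upcrossings of each rational interval, and $\sum_{n\in\Z}\Delta_m(\hx_n)<\infty$. Thus $F(\hx_{-n})$ has a limit $\zeta(f)$, and $\Delta_m(\hx_{-n})\to0$.

The conditional expectation of $O_f(x)$ given $w_1,\dots,w_m$ is
$$
\sum_{i<m}f(W_ix)+F(W_mx).
$$
Along $x=\hx_{-n}$ it tends to $\zeta(f)$ in $L^2(\beta)$. As $m$ is arbitrary, \eqref{eq:L2} gives weak convergence. The same bound passes from a countable dense family of functions $f$ to all of $C_c(\hX)$.

Equivariance holds because $\alpha_t$ commutes with $H$. Finally, for large $l$, the $\bQ$-mean of $F$ at the first passage above $-l$ is $\int\sum_{n\in\Z}f(\hx_n)\,d\bQ$. This is a fixed multiple of $\hat\nu(f)$, and bounded convergence gives the last claim.
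\end{proof}

\begin{lem}\label{lem:egorov}
Let $\cZ$ be a Borel set of Radon measures which contains $\bQ$-almost every $\zeta$. There is $\cA\subset\widehat\Omega$ with $\bQ(\cA)>0.99$ and the following property. If each $x_j$ lies on some trajectory of $\cA$ and $\hgt x_j\to-\infty$, then a subsequence of $(x_j)$ is generic for an element of $\cZ$.
\end{lem}
\begin{proof}
Choose a sequence $(f_i)$ dense in $C_c(\hX)$, for uniform convergence with supports in a common compact set. Choose $(\Psi_m)$ dense in $L^2(\beta)$, and put
$$
\delta(x,\zeta)=\sum_{i,m}2^{-i-m}\min\Big\{1,\Big|\int\Psi_m\cdot\big(O_{f_i}(x)-\zeta(f_i)\big)\,d\beta\Big|\Big\}.
$$
Almost surely, $\sup\{\delta(\hx_n,\zeta):t_n\le-l\}\to0$ as $l\to\infty$. By Egorov's theorem and inner regularity, we can choose $\cA$ on which this convergence is uniform and $\zeta$ stays in a vaguely compact subset of $\cZ$.
\end{proof}

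Let $\fd$ be the space of $(t,V)\in\operatorname{Lie}\cN$ with $V\in\im D$. Explicitly,
$$
\fd=\{(t,V):\ V\in\im D,\ [V,\se]=2t\se\}.
$$
We identify $\fv$ with the subspace $t=0$ of $\fd$. Let $\fd_\zeta$ be the intersection of $\fd$ with the Lie algebra of the stabilizer of $\zeta$ in $\cN$.

\begin{lem}\label{lem:constant}
If $\nu$ is ergodic, then $\fd_\zeta$ is almost surely equal to one subspace $\fd_\nu$. This subspace is $\Ad\alpha_t$-invariant, and $\exp\fd_\nu$ preserves $\hat\nu$.
\end{lem}
\begin{proof}
The map $\zeta\mapsto\fd_\zeta$ is Borel, and $\fd_{\alpha_t\zeta}=\Ad(\alpha_t)\fd_\zeta$. Recurrent points of a diagonalizable flow on a Grassmannian are fixed. Poincar\'e recurrence and ergodicity give the first two claims, and Proposition \ref{prop:zeta} gives the third.
\end{proof}

\section{Asymptotic Pairs}\label{sec:pairs}

In this section $\nu$ is ergodic. For $g\in S$ write $g^{(t)}=\varphi(a_t)g\varphi(a_{-t})$.

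\begin{defn}
Two trajectories form an \emph{asymptotic pair} with data $(r,g)$ if they have the same letters $w_1,w_2,\dots$, and
\begin{equation}\label{eq:pair}
x_0=[h_0,y],\qquad x_0'=[h_0v_r,gy],\qquad r\in\R,\quad g\in\exp\fs^-.
\end{equation}
\end{defn}
The two points differ in the base exactly when $r\ne0$. Below, $\mathrm H$ and $\mathrm I$ denote entropy and mutual information, and $Q_a^b$ stands for $(Q_i)_{a\le i\le b}$.

\begin{lem}\label{lem:info}
Let $(\eta_i,Q_i)_{i\in\Z}$ be a stationary process, where $\eta_i$ takes values in a standard Borel space and $Q_i$ is discrete with finite entropy. For every $m$,
$$
\mathrm I(\eta_{-m}^{-1};Q_n^\infty\mid\eta_0^\infty)\to0\qquad\text{as }n\to\infty.
$$
\end{lem}
\begin{proof}
Put $E(a,b)=\mathrm H(Q_0\mid Q_1^b,\eta_{-a}^\infty)$. This decreases in $a$ and in $b$. By the chain rule,
$$
I_N:=\mathrm I(\eta_{-m}^{-1};Q_n^N\mid\eta_0^\infty)=\sum_{i=n}^N\big(E(i,N-i)-E(i+m,N-i)\big).
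$$
All terms are nonnegative. Sum over $N\le M$, and telescope in $i$ with $b=N-i$ fixed. This gives
$$
\sum_{N=n}^MI_N\le m\sum_{b=0}^M\big(E(n,b)-E(\infty,b)\big).
$$
Since $I_N$ increases, $\lim_NI_N\le m\big(E(n,\infty)-E(\infty,\infty)\big)$. This tends to $0$ by martingale convergence.
\end{proof}

\begin{prop}\label{prop:pairs}
For all $m\ge1$ and $\e>0$ there is a $\sigma$-algebra $\cF$ on $\Omega$ such that:
\begin{enumerate}
\item $\mathrm I(w_{-m+1}^0;\cF)\le\e$;
\item two trajectories drawn independently given $\cF$ almost surely form an asymptotic pair.
\end{enumerate}
\end{prop}
\begin{proof}
Give $\widetilde X=H\times_PS=K\times S$ the product of the usual metric on $K$ and a right-invariant metric on $S$. It is a Riemannian cover of $X$. Each $w\in H$ acts on it with Lipschitz constant at most $\Lip(w):=C\|w\|^C$, for some $C\ge1$. Fix a compact set $X_0\subset X$ of positive measure. Choose $\delta_0$ so that distinct lifts of a point of $X_0$ are more than $2\delta_0$ apart.

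If $x_0\in X_0$, let $n_+$ be the first return time to $X_0$ and put
$$
M=\Big\lceil\sum_{i=1}^{n_+}\log\Lip(w_i)\Big\rceil.
$$
By Kac's formula, $M$ is integrable. For each $j\ge1$ and each value of $M$, fix a partition of $X_0$ into $O((je^M)^{\dim X})$ sets of diameter at most $\delta_0e^{-M}/j$. Let $Q^{(j)}_0$ record whether $x_0\in X_0$ and, if so, the value of $M$ and the set containing $x_0$. This variable has finite entropy. Let $Q_i^{(j)}$ be its shifts.

We choose $n_1,n_2,\dots\ge1$ in turn. Apply Lemma \ref{lem:info} to $Q^{(j)}$ and
$$
\eta_i=\big(w_{i+1},Q^{(1)}_{n_1+i},\dots,Q^{(j-1)}_{n_{j-1}+i}\big),
$$
and take $n=n_j$ so large that the information there is at most $2^{-j}\e$. Let $\cF$ be generated by $w_1^\infty$ and all $Q^{(j)}_i$ with $i\ge n_j$. The letters are independent, so the chain rule gives (1).

Consider two trajectories as in (2). From time $n_1$ on, they visit $X_0$ at the same times. At the first such visit, lift the two points to nearest points of $\widetilde X$, and move the lifts by the common letters. By the choice of $M$, the lifts stay within $\delta_0$ up to and including the next visit. There they are again nearest lifts. By induction this persists, and from the first visit after $\max(n_1,n_j)$ on, their distance is at most $\delta_0/j$. So the distance tends to $0$.

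In particular $k_n$ and $k_n'$ approach each other. Hence $k_0e_1$ and $k'_0e_1$ lie on the same side of $\ell_0$, and $k'_0P=h_0v_rP$ for some $r$. At time $0$ the lifts are therefore $[h_0,\tilde y]$ and $[h_0v_r,g\tilde y]$, with $g\in S$. Taking $t_0=0$, at time $n$ they are
$$
[h_n,\varphi(a_{t_n})\tilde y]\quad\text{and}\quad[h_nv_{re^{-2t_n}},\,g^{(t_n)}\varphi(a_{t_n})\tilde y].
$$
Along a sequence of times at which $h_n$ is bounded, we get $g^{(t_n)}\to e$. Then $\Ad(g)\sa$ lies in $\sa+\fs^-=\Ad(\exp\fs^-)\sa$. So $g=g_-g_0$, where $g_-\in\exp\fs^-$ and $g_0$ commutes with $\varphi(a_t)$. Now $g^{(t)}\to g_0$, which forces $g_0=e$.
\end{proof}

\begin{cor}\label{cor:pairs}
For suitable $m$ and $\e$, the pairs of Proposition \ref{prop:pairs} have $r\neq0$ with positive probability.
\end{cor}
\begin{proof}
Let $\xi$ be a function of $\R k_0e_1$ taking two values with equal probability. It is determined by the past letters, so $\mathrm I(w_{-m+1}^0;\xi)>\frac12\log2$ for large $m$. With $\e=\frac12\log2$, the variable $\xi$ is not $\cF$-measurable.
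\end{proof}

\section{The exponential drift}\label{sec:drift}

We apply the same random word to two generic sequences and compare the results. For $d=1+rs>0$ we have
\begin{equation}\label{eq:bruhat}
u_sv_r=v_{r/d}\,a_{\log d}\,u_{s/d}.
\end{equation}

\begin{lem}\label{lem:drift}
Suppose that
$$
x_j=[b_ja_{-l_j},y_j]\quad\text{and}\quad x'_j=[b_jv_{r_j}a_{-l_j},g_jy_j]
$$
are generic for $\zeta$ and $\zeta'$, where $b_j\to b$ in $H$, $l_j\to\infty$ and $r_j\to r_\infty$. Put $T_j=e^{2l_j}$ and $J=\{s:1+r_\infty s>0\}$. Assume that
\begin{equation}\label{eq:q}
q_j(s)=\varphi(u_{T_js/(1+r_js)})\,g_j\,\varphi(u_{-T_js})
\end{equation}
converges locally uniformly on $J$ to a smooth map $q$, and that
$$
\bq(s)=\big(-\log(1+r_\infty s),\,q(s)\big)\in\cN\qquad(s\in J).
$$
If $\beta(s(b)\in J)>0$, then for uncountably many $s\in J$ the vector $\bq(s)^{-1}\bq'(s)$ lies in the Lie algebra of the stabilizer of $\zeta$.
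\end{lem}
\begin{proof}
Write $W_nb_j=ka_{t+l_j}u_s$, so that $s=s_n(b_j)$, and put $d=1+r_js$. If $d>0$, then \eqref{eq:bruhat} gives, with $y=\varphi(u_{T_js})y_j$,
\begin{equation}\label{eq:compare}
W_nx_j=[ka_t,y],\qquad W_nx_j'=[ka_t\,v_{r_j/(dT_j)}\,a_{\log d},\ q_j(s)y].
\end{equation}

Fix $f\in C_c(\hX)$ and $\psi\in C_c(J)$, and write $\sigma=s(b)$. As $j\to\infty$, the times $n$ at which $W_nx_j$ or $W_nx'_j$ has bounded height tend to infinity. By \eqref{eq:sn} and \eqref{eq:compare}, almost surely on the event $\psi(\sigma)\ne0$,
$$
\sup_n\big|f(W_nx_j')-f(\bq(\sigma)W_nx_j)\big|\to0.
$$
The number of nonzero terms is bounded in $L^2(\beta)$ by Lemma \ref{lem:visits}. Hence
$$
\int\psi(\sigma)\,O_f(x'_j)\,d\beta-\int\psi(\sigma)\,O_{f\circ\bq(\sigma)}(x_j)\,d\beta\to0.
$$

The first integral tends to $\zeta'(f)\int\psi(\sigma)\,d\beta$. For the second, approximate $s\mapsto f\circ\bq(s)$ uniformly by step functions on the support of $\psi$. By \eqref{eq:L2} and genericity, its limit is $\int\psi(\sigma)\,\zeta(f\circ\bq(\sigma))\,d\beta$. Since $\psi$ and $f$ are arbitrary, $\bq(\sigma)\zeta=\zeta'$ almost surely on $\{\sigma\in J\}$.

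The law of $\sigma$ has no atoms, so the set $\{s\in J:\bq(s)\zeta=\zeta'\}$ has uncountably many non-isolated points. Let $s_i\to s$ within this set, with $s_i\ne s$. The elements $\bq(s)^{-1}\bq(s_i)$ lie in the stabilizer of $\zeta$, which is closed. The claim follows.
\end{proof}

To an asymptotic pair with data $(r,g)$ we attach the polynomial
\begin{equation}\label{eq:poly}
e^{sD}\Ad(g^{-1})\se-(1+rs)^2\se=\sum_{i,\chi}s^i\,V_{i,\chi},
\end{equation}
where $V_{i,\chi}$ has weight $\chi$. All weights of $\Ad(g^{-1})\se-\se$ are less than $2$. So $V_{i,\chi}\ne0$ implies $\chi<2(i+1)$, and the number
$$
\theta=\max\Big(\{0\}\cup\Big\{\frac{\chi}{2(i+1)}:V_{i,\chi}\ne0\Big\}\Big)
$$
lies in $[0,1)$. A drift of unit size is seen at height $t$ if the word is changed from height $\theta t$ onwards.

\begin{prop}\label{prop:drift}
Let $\nu$ be ergodic. For almost every pair given by Proposition \ref{prop:pairs}, the following hold.
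\begin{enumerate}
\item If $\theta>0$, then $\fd_\nu\cap\fv\ne0$.
\item If $\theta=0$, then $\big(\varphi(u_{s/(1+rs)})g\varphi(u_{-s})\big)^{(t)}$ converges as $t\to\infty$ whenever $1+rs>0$. If moreover $r\ne0$, then $\fd_\nu\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cA$ be given by Lemma \ref{lem:egorov} for $\cZ=\{\zeta:\fd_\zeta=\fd_\nu\}$. Let $\cA'$ be the set of lifted trajectories with $|t_n|\le R$ and $\|h_n\|\le R$ for some $n$. Take $R$ so large that $\bQ(\cA')>0.99$.

Lift the pair to trajectories $\hx,\hx'$ by reading \eqref{eq:pair} in $\hX$. Both members of the pair have law $\bP$. So we may assume that both lifts satisfy the ergodic theorem for $\alpha_t$ and the sets $\cA,\cA'$. For $n\ge0$,
\begin{equation}\label{eq:flowpair}
\begin{aligned}
\alpha_t\hx_n&=[h_na_{t_n-t},\ \varphi(a_t)y],\\
\alpha_t\hx'_n&=[h_nv_{re^{-2t_n}}a_{t_n-t},\ g^{(t)}\varphi(a_t)y].
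\end{aligned}
\end{equation}

{\bf Choice of times.} We choose $\tau_j\to\infty$ such that $\alpha_{\tau_j}\hx$ and $\alpha_{\tau_j}\hx'$ lie in $\cA$. If $\theta>0$, we also require $\alpha_{\theta\tau_j}\hx\in\cA'$. Each condition holds on a set of density more than $0.99$, so this is possible.

If $\theta>0$, we obtain $n_j\to\infty$ such that $h_{n_j}$ and $t_{n_j}-\theta\tau_j$ are bounded. If $\theta=0$, we put $n_j=0$. Now take $(t,n)=(\tau_j,n_j)$ in \eqref{eq:flowpair}. The resulting sequences have the form required in Lemma \ref{lem:drift}, with
$$
b_j=h_{n_j},\qquad l_j=\tau_j-t_{n_j},\qquad r_j=re^{-2t_{n_j}},\qquad g_j=g^{(\tau_j)}\to e.
$$
Since $\theta<1$, we have $l_j\to\infty$. Pass to a subsequence along which $b_j$ and $t_{n_j}-\theta\tau_j$ converge and the two sequences are generic for measures $\zeta,\zeta'\in\cZ$. We have $r_\infty=0$ if $\theta>0$, and $r_\infty=r$ if $\theta=0$.\\

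{\bf The limit curve.} Differentiating \eqref{eq:q} gives
$$
q_j(s)^{-1}q_j'(s)=\frac{\Pi_j(s)}{(1+r_js)^2},
$$
where
\begin{equation}\label{eq:Pi}
\begin{aligned}
\Pi_j(s)&=T_j\Big(e^{T_jsD}\Ad(g_j^{-1})\se-(1+r_js)^2\se\Big)\\
&=\sum_{i,\chi}e^{\chi\tau_j-2(i+1)t_{n_j}}\,s^i\,V_{i,\chi}.
\end{aligned}
\end{equation}
By the definition of $\theta$, the polynomials $\Pi_j$ converge to a polynomial $\Pi$, and $\Pi\ne0$ if $\theta>0$. Since $q_j(0)\to e$, the maps $q_j$ converge locally uniformly on $J$ to the solution of
$$
q^{-1}q'=\Pi(s)/(1+r_\infty s)^2,\qquad q(0)=e.
$$
When $\theta=0$, this argument applies to any sequence $\tau_j\to\infty$, with the same limit. That proves the first claim of (2).

Since $\Pi_j/T_j\to0$, we have
$$
\Ad(q_j(s)^{-1})\se=e^{T_jsD}\Ad(g_j^{-1})\se\to(1+r_\infty s)^2\se.
$$
Hence $\bq(s)\in\cN$.

Next, $\Pi$ takes values in $\im D$. For the nonconstant terms this is visible in \eqref{eq:Pi}, because $\se\in\im D$. The constant term is the limit of $T_j(\Ad(g_j^{-1})\se-\se)$. By the constant rank theorem, $\gamma\mapsto\Ad(\gamma)\se$ maps a small neighbourhood of $e$ onto a submanifold with tangent space $\im D$ at $\se$. So the constant term lies in $\im D$ too. Therefore
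$$
\bq(s)^{-1}\bq'(s)=\Big(\frac{-r_\infty}{1+r_\infty s},\ \frac{\Pi(s)}{(1+r_\infty s)^2}\Big)\in\fd.
$$

{\bf Conclusion.} If $\theta>0$, then $J=\R$. Lemma \ref{lem:drift} gives $\Pi(s)\in\fd_\nu\cap\fv$ for uncountably many $s$, which proves (1).

If $\theta=0$, then $b=h_0$. Almost surely $\ell_0$ lies in the support of the law of $\ell$. So $0$ lies in the support of the law of $s(b)$, and $\beta(s(b)\in J)>0$. Lemma \ref{lem:drift} gives an element of $\fd_\nu$ with first coordinate $-r/(1+rs)$. This proves (2).
\end{proof}

\begin{cor}\label{cor:dichotomy}
Let $\nu$ be ergodic.
\begin{enumerate}
\item If $\fd_\nu\cap\fv\neq0$, there is a nonzero weight vector $V\in\fv$ such that almost every $\nu_k$ is invariant under $\exp(\R V)$.
\item If $\fd_\nu\cap\fv=0$, then $\varphi$ has a splitting $(\rho,c)$ such that almost every $\nu_k$ is $(c_t)$-invariant.
\end{enumerate}
\end{cor}
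\begin{proof}
Let $V\in\ker D$ be a weight vector such that $(0,\exp\R V)$ preserves $\hat\nu$. By \eqref{eq:lift}, $\exp(\R V)$ then preserves almost every $\nu_k$. Together with Lemma \ref{lem:constant}, this gives (1).

By Corollary \ref{cor:pairs} and Proposition \ref{prop:drift}, $\fd_\nu\ne0$. In case (2) it is therefore a line, spanned by some $(1,\sh)$. Since the line is $\Ad\alpha_t$-invariant, $[\sa,\sh]=0$. Also $[\sh,\se]=2\se$ and $\sh\in\im D$.

By Morozov's lemma \cite[Ch.~III, \S11]{Jac}, valid in any real Lie algebra, the last two conditions give $\mathsf f$ with $[\sh,\mathsf f]=-2\mathsf f$ and $[\se,\mathsf f]=\sh$. By (A2), this triple, which may be zero, defines $\rho$. The vector $\sa-\sh$ commutes with $\se$ and $\sh$, hence with $\rho(H)$. Put $c_t=\exp t(\sa-\sh)$. The flows generated by $(1,\sa)$ and $(1,\sh)$ both preserve $\hat\nu$, so $(0,c_t)$ does as well. As $\sa-\sh\in\ker D$ has weight zero, almost every $\nu_k$ is $(c_t)$-invariant.
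\end{proof}

\section{Disintegration along a unipotent flow}\label{sec:ratner}

We use Ratner's results in the following form. When $S$ is disconnected, they are applied on each component of $Y$.

\begin{thm}[{\cite[Thms.~1 and 1.1]{Ratner}}]\label{thm:ratner}
A probability measure on $Y$ which is invariant and ergodic under an $\Ad$-unipotent one-parameter subgroup is homogeneous. The set of all such measures is a countable union of $S$-orbits.
\end{thm}

\begin{prop}\label{prop:reduce}
In case (1) of Corollary \ref{cor:dichotomy}, there are a reduction $(L,m_0)$ with $\dim L>0$ and an ergodic stationary measure $\nu'$ on $H\times_PY'$ satisfying Theorem \ref{thm:main}(1). For $\nu$-almost every $[k,y]$, the orbit $Ly$ has finite volume and $\exp(\R V)\subset L$ acts ergodically on it.
\end{prop}
\begin{proof}
Let $m_y=\lim_{T\to\infty}\frac1T\int_0^T\delta_{\exp(tV)y}\,dt$ whenever the limit exists. Then $\nu_k=\int m_y\,d\nu_k(y)$ is the ergodic decomposition of $\nu_k$. The group $\varphi(P)$ multiplies $V$ by positive scalars, so $m_{\varphi(p)y}=\varphi(p)m_y$. By Theorem \ref{thm:ratner} and the ergodicity of $\nu$, almost all $m_y$ lie in one orbit $Sm_0$.

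Let $S_0$ be the stabilizer of $m_0$ and $L$ its identity component. Since $m_0$ is ergodic under a one-parameter subgroup, it is carried by one $L$-orbit. The group $S_0$ preserves this orbit, which has finite volume. So conjugation by $S_0$ preserves Haar measure on $L$. Thus $S_0$ fixes, up to sign, a nonzero vector $\mathbf v_0\in\bigwedge^{\dim L}\operatorname{Lie}L$.

Put $\mathbf v(y)=\pm g\mathbf v_0$ when $m_y=gm_0$. By Lemma \ref{lem:vector}, this vector is almost surely constant and fixed by $\varphi(P)$. After replacing $m_0$ by a translate, it equals $\pm\mathbf v_0$. Then $\varphi(P)$ normalizes $L$, and $m_y\in N_S(L)m_0$ almost surely. Let $\nu'$ be the image of $\nu$ under the $H$-equivariant map $[h,y]\mapsto[h,m_y]$.
\end{proof}

\section{The untwisted case}\label{sec:untwisted}

Suppose now that $\varphi$ is the restriction of a homomorphism $\rho:H\to S$. Then $z[h,y]=\rho(h)y$ defines an equivariant map $X\to Y$. Let $\lambda$ be the image of $\nu$ under this map, and let $Z$ be the centralizer of $\rho(H)$. The next proposition belongs to the setting of \cite{BQ2,EL}. We give a proof, since the tools are at hand.

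\begin{prop}\label{prop:untwisted}
Suppose that $\nu$ is ergodic and $\fd_\nu\cap\fv=0$. Then the image of $\nu$ in $\mathbb{P}^1(\R)\times Y$ is $\nu_F\otimes\lambda$. The measure $\lambda$ is $\rho(\Gamma_\mu)$-invariant, ergodic and homogeneous. Its support is compact and lies in finitely many $Z$-orbits.
\end{prop}
\begin{proof}
{\bf Step 1: invariance.} Consider a typical pair from Proposition \ref{prop:pairs}. By Proposition \ref{prop:drift}(1), $\theta=0$. Write $\rho(v_r)g=\exp V$ with $V\in\fs^-$. By \eqref{eq:bruhat}, for $d=1+rs>0$,
$$
\rho(u_{s/d})\,g\,\rho(u_{-s})=\rho(v_{r/d}a_{\log d})^{-1}\exp(e^{sD}V).
$$
By Proposition \ref{prop:drift}(2), the elements $\exp(\Ad\rho(a_t)e^{sD}V)$ stay bounded as $t\to\infty$. They are $\Ad$-unipotent, so $\ad(\Ad\rho(a_t)e^{sD}V)$ stays bounded too.

Applying this operator to $\sa$, we see that $e^{sD}V$ has no component of positive weight for small $s$. So neither does any $D^iV$. But $D^m$ maps the weight space $-m$ injectively to the weight space $m$. Hence $V=0$, which means that $z(x_0')=z(x_0)$.

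It follows that $z(x_0)$ is $\cF$-measurable, and so $\mathrm I(w_{-m+1}^0;z(x_0))\le\e$. As $m$ and $\e$ are arbitrary, $z(x_0)$ is independent of $(w_n)_{n\le0}$. In particular it is independent of $\R k_0e_1$, which gives the product structure. The law of $z(x_0)$ given $w_0$ is $\rho(w_0)\lambda$, so $\lambda$ is $\rho(\Gamma_\mu)$-invariant. It is ergodic because $\nu$ is.\\

{\bf Step 2: some $Z$-orbit has positive measure.} Assume the contrary. In this step we replace $\nu$ by its average with its image under $[h,y]\mapsto[-h,\rho(-I)y]$. This involution commutes with $H$ and normalizes $\exp\fv$, so we still have $\fd_\zeta\cap\fv=0$ almost surely. Let $\cA$ be given by Lemma \ref{lem:egorov} for the set of such $\zeta$.

Realize $\bQ$ on $\mathcal D_0$. A lifted trajectory is determined by $z(x_0)$ and by its \emph{base data}, namely the letters, $k_0$ and $t_0$. By Step 1 and the symmetrization, $z(x_0)$ has law $\lambda$ and is independent of the base data.

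The set of $z$ with $\bQ(\cA\mid z(x_0)=z)>0.9$ has positive measure, so countably many $Z$-orbits cannot cover it. It therefore contains points $z_j$ and $\exp(V_j)z_j$, with $V_j\to0$ and $V_j\notin\operatorname{Lie}Z$. Let $V_j^{(m)}$ be the component of $V_j$ in the $\rho(H)$-isotypic subspace of highest weight $m$. Define $T_j=e^{2l_j}\to\infty$ by
$$
\max_{m\ge1}T_j^m\|V_j^{(m)}\|=1.
$$
Along a subsequence, $T_j^mV_j^{(m)}\to V^{(m)}$ for each $m\ge1$, and some $V^{(m)}$ is nonzero.

For this $m$, the function $k\mapsto D^m\Ad\rho(k)^{-1}V^{(m)}$ is not identically zero. Indeed, $H=PK$, the kernel of $D^m$ is $P$-invariant, and $D^m$ does not kill the module generated by $V^{(m)}$. Being analytic, the function has finitely many zeros in $K$.

The law of $k_0$ has no atoms, and $\bQ$ is $\alpha_t$-invariant. So there is $R$ such that, for every $j$, we can choose base data satisfying all of the following:
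\begin{itemize}
\item the trajectories through $z_j$ and through $\exp(V_j)z_j$ both lie in $\cA$;
\item $k_0$ is at distance at least $1/R$ from those zeros, and $b_j'=h_0a_{t_0}$ has norm at most $R$;
\item for some $n$, the element $b_j=h_na_{t_n+l_j}$ has norm at most $R$.
\end{itemize}
By \eqref{eq:frame}, the points of the two trajectories at time $n$ have the form required in Lemma \ref{lem:drift}, with $r_j=0$ and $g_j=\exp(\Ad\rho(b'_j)^{-1}V_j)$. Pass to a subsequence along which they are generic, $b_j$ converges and $b_j'\to b'$. Then
$$
q_j(s)\to q(s)=\exp\Big(\sum_{m\ge1}\frac{s^m}{m!}D^m\Ad\rho(b')^{-1}V^{(m)}\Big).
$$
This is a nonconstant analytic curve in $\exp\fv$. Lemma \ref{lem:drift} now gives $\fd_\zeta\cap\fv\ne0$ for the limit measure $\zeta$, contrary to the choice of $\cA$.\\

{\bf Step 3: homogeneity.} By ergodicity, $\lambda$ is carried by the finitely many $Z$-orbits of maximal measure. Let $Zz\cong Z/Z_z$ be one of them, and let $\Gamma_1$ be its stabilizer in $\Gamma_\mu$. The action of $\Gamma_1$ on it commutes with $Z$. So it factors through $N_Z(Z_z)/Z_z$, which acts properly on the right.

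Since $\Gamma_1$ preserves a finite measure, its image has compact closure. The $\Gamma_1$-ergodic measure $\lambda|_{Zz}$ is thus the Haar measure on one orbit of this compact group. Choose $z$ on that orbit. The orbit is then $Z_1z$ for a closed subgroup $Z_1<Z$ which preserves $\lambda|_{Zz}$. Hence $\lambda$ is invariant under $Z_1\rho(\Gamma_\mu)$ and is carried by one compact orbit of this group.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We argue by induction on $\dim S$. If $\dim S=0$, we are in Case 1.\\

{\bf Case 1: $\fd_\nu\cap\fv=0$.} Take $L=\{e\}$, so that $Y'=Y$ and $\nu'=\nu$. Let $(\rho,c)$ be given by Corollary \ref{cor:dichotomy}. The two actions of $H$ on $K\times Y$ defined by $\varphi$ and by $\rho|_P$ differ on each fibre by an element of $(c_t)$. The fibre measures of $\nu$ are $(c_t)$-invariant, so $\nu$ is stationary for the second action as well.

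The two actions give the same space $\hX$, the same $\hat\nu$, and hence the same $\bQ$. The limit measure $\zeta$ is determined by the lifted trajectory. So almost every ergodic component of $\nu$ for the second action has $\fd_\zeta\cap\fv=0$ almost surely, and Proposition \ref{prop:untwisted} applies to it. Integrating over the components gives (2) and (3). The measure $\lambda$ is $(c_t)$-invariant because every $\rho(k)\nu_k$ is.\\

{\bf Case 2: $\fd_\nu\cap\fv\ne0$.} Proposition \ref{prop:reduce} gives a reduction $(L_1,m_1)$ and an ergodic stationary measure for the data $(S_1,Y_1,\varphi_1)$, where $S_1=N_S(L_1)/L_1$. These data satisfy (A1) and (A2), and $\dim S_1<\dim S$. So the theorem holds for them, with some reduction $(L_2,m_2)$ and quotient data $(S_2,Y_2,\varphi_2)$.

Let $L$ be the preimage of $L_2$ in $N_S(L_1)$, and put $m_0=\int m\,dm_2(m)$. Then $(L,m_0)$ is a reduction of the original data. The group $S_2$ is a subgroup of $S'=N_S(L)/L$, and taking barycentres gives an $S_2$-equivariant map $Y_2\to Y'$. Push the splitting and the measures forward under these maps. Properties (1)--(3) are preserved, and the proof is complete.\qed

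\section{Application to Spaces of Lattices}\label{sec:lattices}

\subsection{Proof of Corollary \ref{cor:trace}}
We may assume that $\nu$ is ergodic. It suffices to show that $\rho$ is trivial in Theorem \ref{thm:main}. Suppose it is not.

By (3), there are $z\in Y'$ and a subgroup $\Gamma_1$ of finite index in $\Gamma_\mu$ with the following property. For each $\gamma\in\Gamma_1$, some $g_\gamma$ centralizing $\rho(H)$ satisfies $g_\gamma\rho(\gamma)z=z$. The measure $z$ is carried by an orbit $Ly$. So $g_\gamma\rho(\gamma)$ lifts to an element of $N_S(L)$ fixing $y$.

This lift is conjugate to an element of $\PGL_d(\Z)$, so its eigenvalues on $\fs$ are algebraic integers. On the subquotient $\operatorname{Lie}\rho(H)$ it acts as $\Ad\gamma$. Hence the eigenvalues of $\gamma$ are algebraic integers. Every element of $\Gamma_\mu$ has a power in $\Gamma_1$, so all traces in $\Gamma_\mu$ are algebraic integers. This contradicts the hypothesis.\qed

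\subsection{Proof of Theorem \ref{thm:three}}
Here $Y=\SL_3(\R)/\SL_3(\Z)$, $\varphi(u_s)=I+sE_{12}$, and
$$
\varphi(a_t)=\operatorname{diag}\big(e^{(1-\kappa/3)t},\ e^{(-1-\kappa/3)t},\ e^{2\kappa t/3}\big).
$$

{\bf Part (1).} The measure with base $\nu_F$ and Haar fibres is stationary. Let $\nu$ be an ergodic stationary measure on the double cover $X$. We must show that its fibre measures are Haar.

None of the three exponents vanishes. So $\varphi(a_1)$ has determinant different from $1$ on every $\varphi(P)$-invariant line or plane $F$. We claim that such an $F$ is almost surely not rational with respect to the lattice $y_0$. Otherwise, along a set of trajectories of positive measure, the logarithm of the covolume of $F\cap y_n$ would be a constant plus a nonzero multiple of $t_n$. This contradicts Poincar\'e recurrence.

Suppose that $\fd_\nu\cap\fv=0$, so that Case 1 of Section \ref{sec:proof} applies. As $\se$ has rank one, $\rho$ is the sum of the standard representation and a trivial line $F$. Its centralizer $Z$ is abelian, and $F$ is $\varphi(P)$-invariant. For $\lambda$-almost every $z$, a subgroup of finite index in $\Gamma_\mu$ maps $z$ into $Zz$. The commutator subgroup of that subgroup fixes $z$ and is Zariski dense in $H$. Its space of fixed vectors is $F$, which is therefore rational for $z$, and so for $\rho(k)^{-1}z$. This contradicts the claim.

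Thus Proposition \ref{prop:reduce} applies. The resulting group $L$ has an orbit $Ly$ of finite volume on which a unipotent flow is ergodic, for almost every $y$. By \cite[Prop.~3.2]{Shah}, $L$ is then the identity component of a real algebraic group which is defined over the rational structure of $y$ and whose radical is unipotent.

If the radical is nontrivial, its fixed vectors form a rational $\varphi(P)$-invariant line or plane, against the claim. So $L$ is semisimple and noncompact. If $L$ is a reducible copy of $\SL_2(\R)$, its fixed line contradicts the claim. If $L$ is conjugate to $\mathrm{SO}(2,1)^\circ$, its normalizer does not contain $I+E_{12}$. Hence $L=\SL_3(\R)$, as required.\\

{\bf Part (2).} Passing to dual lattices and reordering the basis exchanges $\kappa=3$ and $\kappa=-3$. So let $\kappa=3$. Then
$$
\varphi(a_t)=\operatorname{diag}(1,e^{-2t},e^{2t}).
$$
The three weights of $E$ have the same parity, so $-I$ acts trivially on $Y$.

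Let $Y_1\subset Y$ be the set of lattices containing $e_1$ as a primitive vector. It is $\varphi(P)$-invariant. Projection along $e_1$ makes it a torus bundle $\pi:Y_1\to Y_2$ over the space of unimodular lattices in the plane. On $Y_2$, the group $(u_s)$ acts trivially and $(a_t)$ acts as the geodesic flow.

Let $\mathcal M\subset Y_2$ be a compact minimal set of this flow which is locally the product of a Cantor set and an interval. To obtain one, take the geodesics whose continued fraction codings lie in an infinite minimal subshift of $\{1,2\}^\Z$, and pass to a minimal subset. The set $K\times\pi^{-1}\mathcal M$ is compact and $H$-invariant, so it carries an ergodic stationary measure $\nu$.

Apply Corollary \ref{cor:dichotomy} to the image of $\nu$ in $K\times Y_2$. There $\se=0$, so $\fv=0$ and $\rho$ is trivial. Hence almost every $\pi_*\nu_k$ is invariant under the geodesic flow, and so has support $\mathcal M$. The same holds for the fibre measures of the image of $\nu$ in $X(E)$, which are averages of $\nu_k$ and $\nu_{-k}$.

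If such a measure were homogeneous, its support would be a compact manifold. The continuous image $\mathcal M$ of that manifold would be locally connected, which it is not.\qed

\end{document}
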